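# The probability that a random graph is triangle-free: an asymptotic formula for every $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the probability that $G(n,p)$ is triangle-free up to a factor $1+o(1)$, uniformly in $p\in(0,1)$. Such formulas were known for $p\le n^{-1/2-\varepsilon}$ and for $p$ at least about $\sqrt{\log n/n}$. The range in between contains a first-order phase transition, and there only the leading order of the logarithm was known. We deduce that the transition has a window of width $n^{-2}$ and that the ordered phase dominates at the critical point, as conjectured by Jenssen, Perkins, Potukuchi and Simkin. We also count triangle-free graphs with $\Theta(n^{3/2})$ edges asymptotically, outside the interval of densities skipped by the transition.

## 1. Introduction

Let $P_n(p)$ be the probability that $G(n,p)$ is triangle-free. Throughout, $p=c/\sqrt n$, where $c$ may depend on $n$.

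### 1.1 Previous work

*Sparse range.* Extending Wormald [W], Stark and Wormald [SW] showed that for $p\le n^{-1/2-\varepsilon}$, $P_n(p)$ is asymptotic to the exponential of a truncated power series in $n$ and $p$. Mousset, Noever, Panagiotou and Samotij [MNPS] obtained a general version in terms of cumulants. The number of terms needed is unbounded as $\varepsilon\to0$.

*Dense range.* Erdős, Kleitman and Rothschild [EKR] proved that almost all triangle-free graphs are bipartite. Prömel and Steger [PS] and Osthus, Prömel and Taraz [OPT] extended this down to $p=(\sqrt3+\varepsilon)\sqrt{\log n/n}$. Jenssen, Perkins and Potukuchi [JPP] obtained asymptotic formulas down to slightly below $\sqrt{\log n/n}$.

*In between.* The leading order of $\log P_n(p)$ was found for $c\to0$ in [JŁR], for $c\to\infty$ in [Ł], and for $c<e^{-1/2}$ by Jenssen, Perkins, Potukuchi and Simkin [JPPS1]. Recently Kwan and Pham [KP], and independently [JPPS3], gave a variational formula for every fixed $c$. Kwan and Pham solved the variational problem and found a single phase transition, at $c^*=4.3408\ldots$. For fixed $c$ these results determine $P_n(p)$ up to a factor $\exp(o(n^{3/2}))$.

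### 1.2 Results

Define $b=b(c)$ by $be^{b^2}=c$, and put
$$\psi(b)=\tfrac12\Big(b^2-\tfrac12b^4-\log(1+b^2)\Big)+\tfrac1{24}b^6,\qquad B_n(p)=\tfrac12\sum_k\binom nk(1-p)^{\binom k2+\binom{n-k}2}.$$

**Theorem 1.** There are real-analytic functions $f_0,\dots,f_3$ on $[0,4.4]$ and $g_0,\dots,g_3$ on $[4.3,\infty)$, with $g_j(c)=O(e^{-0.4c^2})$, such that the following holds. Let
$$\mathrm{Dis}=\exp\big(n^{3/2}f_0(c)+nf_1(c)+n^{1/2}f_2(c)+f_3(c)\big),$$
$$\mathrm{Ord}=B_n(p)\exp\big(n^{3/2}g_0(c)+ng_1(c)+n^{1/2}g_2(c)+g_3(c)\big).$$
Then, uniformly in $p\in(0,1)$,
$$P_n(p)=(1+o(1))\big(\mathbf 1_{c\le4.4}\,\mathrm{Dis}+\mathbf 1_{c\ge4.3}\,\mathrm{Ord}\big).$$
Moreover $f_0=\frac12(b+\frac23b^3-c)$ and $f_1=\psi(b)-\frac14(c-b)^2$.

The leading terms $f_0$ and $g_0$ give the known rate function. The rest of the formula is new in the gap described above. All eight functions are defined by explicit convergent recursions in Sections 4 and 5. As a check,
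$$f_0=-\tfrac16c^3+\tfrac14c^5-\tfrac7{12}c^7+\tfrac{27}{16}c^9-\cdots,\qquad f_1=-\tfrac38c^6+\cdots,$$
in agreement with the corresponding coefficients in [SW, Theorem 1.2].

Call a graph *ordered* if some cut contains at least $99\%$ of its edges.

**Theorem 2.** There are constants $a>6$ and $\vartheta\approx0.117$, and a sequence $p_c(n)=c^*/\sqrt n-(a+o(1))/n$, with the following property. For fixed $y\in\mathbb R$ and $p=p_c(n)+y/n^2$,
$$\Pr\big(G(n,p)\text{ is ordered}\mid\text{triangle-free}\big)\to\frac1{1+e^{-\vartheta y}}.$$
At $p=c^*/\sqrt n$ this probability tends to $1$.

The last assertion is the final part of [JPPS1, Conjecture 1] in the triangle-free case. It is decided by the terms of order $n$ in the exponent.

Let $m_-=0.575\ldots$ and $m_+=1.083\ldots$ be the numbers of edges, divided by $n^{3/2}$, in the two phases at $c^*$.

**Theorem 3.** Suppose that $m/n^{3/2}$ converges to a point of $(0,m_-)\cup(m_+,\infty)$. Then the number of triangle-free graphs on $[n]$ with $m$ edges is given, up to a factor $1+o(1)$, by (6.1) below. If the limit is less than $m_-$ and $m/\binom n2=b/\sqrt n$, this number is
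$$(1+o(1))\binom{\binom n2}{m}\exp\Big(-\tfrac16b^3n^{3/2}+\psi(b)\,n+\psi_2(b)\,n^{1/2}+\psi_3(b)\Big),$$
where $\psi_2,\psi_3$ are real-analytic.

We do not treat $m/n^{3/2}\in[m_-,m_+]$.

**Method.** Like Stark and Wormald, we use exact recursions for subgraph statistics. Ours form an infinite linear system. In the disordered phase the system is not a small perturbation. However, in the Fourier basis its leading part is triangular with respect to the grading $2v(H)-|H|$, so it is a contraction in a strongly weighted norm. The key estimate, Lemma 7, shows that qualitative closeness in cut norm already bounds the true correlations in that norm. The general plan of bootstrapping a large deviation estimate through exact equations is borrowed from random matrix theory [BG]. In the ordered phase we start from the defect representation of [JPP].

### 1.3 Conventions

Graphs are identified with their edge sets. We write $|H|$ for the number of edges and $v(H)$ for the number of non-isolated vertices. The number of ordered adjacent pairs in $U\times U'$ is $e(U,U')$. Put
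$$\lambda=\frac p{1-p},\qquad M=\frac{n\lambda^2}2 .$$
For a family $\mathcal A$ of triangle-free graphs on $[n]$, let $Z(\mathcal A)=\sum_{G\in\mathcal A}\lambda^{|G|}$, and let $Z$ be the sum over all of them. Thus $P_n(p)=(1-p)^{\binom n2}Z$.

Let $\mathbb P$ be the law of $G(n,p)$ conditioned to be triangle-free. The *hard-core model* on a graph gives each independent set $I$ probability proportional to $\lambda^{|I|}$. In both models each element is present with probability at most $p$, given all the others. So both are stochastically dominated by independent Bernoulli$(p)$ variables, even after conditioning on some coordinates. We call this *domination*.

A quantity is *negligible* if it is $O(\exp(-n^{\gamma}))$ for some fixed $\gamma>0$. An event holds *w.o.p.* if its complement has negligible probability. The notation $\tilde O$ hides powers of $\log n$. Uniformity in $c$ is obtained by passing to subsequences on which $c$ converges in $[0,\infty]$.

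### 1.4 Quoted results

Let $h(x)=x\log x-x+1$. For a graphon $W:[0,1]^2\to[0,1]$ put
$$\mathcal J_c(W)=\int h(W)+\frac{c^2}3\,t(K_3,W),$$
where $t(K_3,W)$ is the triangle density. Write $(w_0,w_1)$ for the graphon with two equal blocks, value $w_0$ inside the blocks and value $w_1$ between them.

* **(Q1)** [KP, Corollary 1.2] If $c\to c_\infty\in(0,\infty)$, then $\log P_n(p)=-(\min\mathcal J_{c_\infty}+o(1))\,pn^2/2$.
* **(Q2)** [HL, Theorem 1.3] For $0<r<1$, every minimiser of $\int h(W)$ subject to $t(K_3,W)\le r^3$ is, up to relabelling, of the form $(w_0,w_1)$, possibly constant.
* **(Q3)** [KP, Theorem 1.6 and the discussion after it] Among the graphons $(w_0,w_1)$, the minimiser of $\mathcal J_c$ is constant for $c<c^*$ and is a single non-constant graphon for $c>c^*$. Both are minimisers at $c^*$.
* **(Q4)** [JPP, Theorem 2.9; see also JPPS2, Section 4] If $c\to\infty$, then with $\mathbb P$-probability $1-o(1)$ there is a partition $(A,B)$ with $||A|-|B||\le n/10$ such that $G[A]\cup G[B]$ has maximum degree at most $1/(96e^3\lambda)$.
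* **(Q5)** [OPT] If $c\ge2\sqrt{\log n}$, then $G$ is bipartite with $\mathbb P$-probability $1-o(1)$.

The solution of the variational problem in [KP] is computer-assisted, and [HL] builds on it.

A minimiser of $\mathcal J_c$ is positive almost everywhere, since $h'(0)=-\infty$. It also solves the constrained problem at its own triangle density. By (Q2), the list in (Q3) therefore contains all minimisers. The constant one has value $b/c$.

We need crude bounds on the non-constant minimiser. In this paragraph let $M=c^2/2\ge9.2$. Stationarity gives $w_0=e^{-M(w_0^2+w_1^2)}$ and $w_1=e^{-2Mw_0w_1}$. With $u=\log(w_1/w_0)=M(w_1-w_0)^2>0$ and $L=u/(\cosh u-1)$, these equations become
$$w_1=e^{-L},\qquad M=ue^{2L}(1-e^{-u})^{-2}.$$
The Hessian determinant has the sign of $(1+Le^{-u})(1+L)-L^2e^u$, which is negative for $u\le3$. For $3\le u\le9$ the displayed formula gives $M<9.2$. Hence $u>9$, and
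$$w_1\ge0.99,\qquad w_0\le e^{-0.98M}.\tag{1.1}$$

## 2. Coarse structure

We need the structural counterpart of (Q1), with an exponential error bound. We claim no novelty for it, but include a proof. The first lemma is in the spirit of Kleitman and Winston [KW].

**Lemma 4.** For all $C,\varepsilon>0$ there is $\eta>0$ such that the following holds for any fixed $k$, for $p=\Theta(n^{-1/2})$ and for large $n$. Let $V_1,\dots,V_k$ be disjoint sets of $\Omega(n)$ vertices in a graph, and let $w_{ij}\in[0,1]$. Suppose that
$$e(U,U')\ge p(w_{ij}-\eta)|U||U'|$$
whenever $i<j$ and $U\subseteq V_i$, $U'\subseteq V_j$ have relative size at least $\eta$. If $\sum d_i\le C/p$, then a uniformly random set with $d_i$ vertices in each $V_i$ is independent with probability at most
$$\exp\Big(-p\sum_{i<j}w_{ij}d_id_j+\varepsilon/p\Big).$$

*Proof.* At the cost of a bounded factor we may sample with replacement. Draw the vertices one at a time, class by class. Let $U_j$ be the set of vertices of $V_j$ with no neighbour among the draws so far from earlier classes.

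For $i<j$, call a draw from $V_i$ *$j$-bad* if at that moment $|U_j|\ge\eta|V_j|$ and the draw has fewer than $p(w_{ij}-\eta)|U_j|$ neighbours in $U_j$. This has conditional probability at most $\eta$. Let $b_j$ be the number of $j$-bad draws. If $\eta\le e^{-C}$, then when we reach class $j$,
$$|U_j|/|V_j|\le\exp\Big(-p\sum_{i<j}(w_{ij}-\eta)d_i+pb_j\Big).$$
Independence requires all draws from $V_j$ to lie in $U_j$. So the indicator of independence, multiplied by $\prod_j(|V_j|/|U_j|)^{d_j}$, has mean at most $1$.

Let $\Sigma=\sum_jpd_jb_j$. It follows that the probability of independence together with $\Sigma\le\varepsilon/(4p)$ is at most
$$\exp\Big(-p\sum_{i<j} w_{ij}d_id_j+(\eta C^2+\varepsilon/4)/p\Big).$$
Each draw contributes to $\Sigma$ an amount in $[0,C]$ with conditional mean at most $\eta C$. Thus $\mathbb Ee^{\theta\Sigma}\le(1+\eta e^{\theta C})^{C/p}$. Taking $\theta$ large and then $\eta$ small gives $\Pr(\Sigma>\varepsilon/(4p))\le e^{-C^2/p}$, which suffices. ∎

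Given $(w_0,w_1)$ and a bisection $(A,B)$ of $[n]$, let $W_{xy}=w_0$ if $x,y$ are on the same side and $W_{xy}=w_1$ otherwise. Put
$$\operatorname{dist}(G;A,B)=\max_{U,U'\subseteq[n]}\Big|e(U,U')-p\sum_{x\in U,\,y\in U'}W_{xy}\Big|.$$

**Proposition 5.** Let $c\to c_\infty\in(0,\infty)$. For each $\varepsilon>0$ there is $\gamma>0$ such that, with $\mathbb P$-probability at least $1-e^{-\gamma n^{3/2}}$, we have $\operatorname{dist}(G;A,B)\le\varepsilon n^{3/2}$ for some minimiser of $\mathcal J_{c_\infty}$ and some bisection.

*Proof.* Fix a small $\eta>0$, and write $o_\eta(1)$ for quantities that tend to $0$ with $\eta$. Fix $\eta'$ much smaller than $\eta$. By domination and Chernoff's bound, outside probability $e^{-\Omega(n^{3/2})}$ we have $e(U,U')\le p|U||U'|+\eta'pn^2$ for all $U,U'$.

The sparse regularity lemma of Kohayakawa and Rödl [K] then gives an equipartition $V_1,\dots,V_k$, with $1/\eta\le k\le k_0(\eta)$, in which all but $\eta k^2$ pairs are $(\eta,p)$-regular. For a regular pair, let $w_{ij}$ be its density divided by $p$, rounded to a multiple of $\eta$ in $[0,1]$. Set all other $w_{ij}$ to $0$. Then $G/p$ is within $O(\eta)$ of the step graphon $w$ in cut norm. The hypothesis of Lemma 4 holds with parameter $O(\eta)$.

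Let $d_i(v)=|N(v)\cap V_i|$. Call $v\in V_l$ *typical* if
$$\sum_{i<l}\big|d_i(v)-pw_{il}|V_i|\big|\le\sqrt\eta\,pn.$$
The sum of the left side over all vertices is $O(\eta pn^2)$. So only $O(\sqrt\eta\, n)$ vertices are atypical.

There are $e^{O(n\log n)}$ choices for the partition, $w$, and the numbers $d_i(v)$. Fix one. Expose $G(n,p)$ class by class, revealing the neighbours of each $v\in V_l$ in earlier classes. These neighbours must form an independent set. Use Lemma 4, the bound $\Pr(\mathrm{Bin}(m,p)=d)\le e^{-mp\,h(d/mp)}$, and the uniform continuity of $h$ on $[0,1]$. A typical $v\in V_l$ then contributes a conditional probability of at most
$$\exp\Big(-\frac{pn}k\sum_{i<l}h(w_{il})-\frac{p^3n^2}{k^2}\sum_{i<j<l}w_{ij}w_{il}w_{jl}+o_\eta(1)\sqrt n\Big).$$
The product over typical vertices is $\exp\big(-(\mathcal J_{c_\infty}(w)-o_\eta(1))pn^2/2\big)$.

Compare this with (Q1). For any $\kappa>0$ and small enough $\eta$, we get $\mathcal J_{c_\infty}(w)\le\min\mathcal J_{c_\infty}+\kappa$ outside $\mathbb P$-probability $e^{-\Omega(n^{3/2})}$. The space of graphons is compact in cut distance and $\mathcal J_{c_\infty}$ is lower semicontinuous. So for small $\kappa$, the graphon $w$ is as close as we wish to a minimiser. Splitting each $V_i$ in the corresponding proportions gives the bisection. ∎

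Let $\mathcal D$ be the family of triangle-free graphs from which at least $n^{3/2}/10$ edges must be deleted to leave a bipartite graph. For bounded $c\ge4$ we have $b>1$, so graphs close to the constant minimiser need more than $n^{3/2}/5$ deletions. By (1.1), graphs close to the non-constant minimiser need fewer than $n^{3/2}/20$.

## 3. An expansion principle

Let $\mathcal H$ be a set of isomorphism types of finite, possibly vertex-coloured, graphs without isolated vertices, including $\emptyset$. For $K\in[K_*,K_*+1]$, let $\omega_K(H)=K^{|H|}\omega_1(H)$ be positive weights with $\omega_K(\emptyset)=1$. Put
$$\|x\|_K=\sup_H|x(H)|/\omega_K(H).$$

**Lemma 6.** Let $n^{-1}\le\delta\le n^{-1/3}$ and $1\le\Lambda=\tilde O(1)$. Let $T_0,T_1,\dots$ be matrices indexed by $\mathcal H$ whose rows at $\emptyset$ vanish, and let $x$ be a vector with $x(\emptyset)=1$. Assume the following.

* **(a)** For every $K$, the operator norm satisfies $\|T_0\|_K\le3/4$, and $\sum_F|T_j(H,F)|\,\omega_K(F)\le C_j(\Lambda|H|)^{C_j}\omega_K(H)$ for constants $C_j$.
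* **(b)** $\|x\|_{K_*}=O(1)$.
* **(c)** For every fixed $L$, uniformly for $1\le|H|\le\log^2n$,
$$x(H)=\sum_{j<L}\delta^j(T_jx)(H)+\tilde O(\delta^L)\,\omega_{K_*}(H).$$

Define, using the Neumann series for the inverse,
$$x_0=(1-T_0)^{-1}\mathbf 1_\emptyset,\qquad x_j=(1-T_0)^{-1}\sum_{i=1}^jT_ix_{j-i}.\tag{3.1}$$
Then for fixed $K>K_*$, $j$ and $L$ we have $\|x_j\|_K=O(\Lambda^{O(1)})$ and
$$\Big\|x-\sum_{j<L}\delta^jx_j\Big\|_K=\tilde O(\delta^L).$$

*Proof.* By (a), whenever $K'<K$, the matrix $T_j$ maps the $K'$-norm to the $K$-norm with operator norm $O(\Lambda^{O(1)})$. This bounds $x_j$.

Let $R=x-\mathbf 1_\emptyset-\sum_{j<L}\delta^jT_jx$. Then $\|R\|_K=\tilde O(\delta^L)$. For $|H|\le\log^2n$ this is (c). For larger $H$ it follows from (a), (b) and the factor $(K_*/K)^{|H|}$. The vectors $y_L=x-\sum_{j<L}\delta^jx_j$ satisfy
$$(1-T_0)y_L=R+\sum_{j=1}^{L-1}\delta^jT_jy_{L-j}.$$
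Now use induction on $L$, for all $K>K_*$ simultaneously. ∎

Suppose the $T_j$ depend holomorphically on parameters and (a) holds locally uniformly. Then each $x_j(H)$ is holomorphic, by uniform convergence. Its value does not depend on the choice of weights.

## 4. The disordered phase

In this section $\limsup c\le c^*$. Put $\delta=n^{-1/2}$, $q=b\delta$ and $\mu=b^2$. Then $p/q=e^\mu\le4$.

Let $\mathbb P^*=\mathbb P$ if $c\le4$, and $\mathbb P^*=\mathbb P(\cdot\mid\mathcal D)$ if $c>4$. For a vertex set $S$ with $|S|\le n^{1/4}$, define $\mathbb P^S$ in the same way, but conditioning on $G-S\in\mathcal D$. Given $G-S$, the measures $\mathbb P^S$ and $\mathbb P$ agree.

For $c>4$ we have $\mathbb P(\mathcal D)\ge e^{-o(n^{3/2})}$. If $\lim c<c^*$, this follows from Proposition 5. If $c\to c^*$, compare with a slightly smaller $c$, using that $Z(\mathcal D)$ increases with $\lambda$ and that $\lim n^{-3/2}\log Z$ is continuous in $c$.

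Deleting $S$ removes $o(n^{3/2})$ edges. So Proposition 5 gives two facts.

* The total variation distance between $\mathbb P^*$ and $\mathbb P^S$ is negligible.
* If $c$ is bounded away from $0$, then w.o.p. under $\mathbb P^*$,
$$e(U,U')=q|U||U'|+o(n^{3/2})\ \text{ for all }U,U',\qquad\Delta(G)\le2c\sqrt n.\tag{4.1}$$

The degree bound follows from domination under $\mathbb P^{\{v\}}$.

Let $X_{xy}$ be the indicator of the edge $xy$, and put $Y_{xy}=X_{xy}/q-1$. Write $X_H$ and $Y_H$ for products over the edges of $H$. Let $\mathcal H$ consist of the triangle-free graphs. Set $x(H)=\mathbb E^*Y_H$ if $|H|\le\log^{11}n$, and $x(H)=0$ otherwise. For a constant $\varepsilon\in(0,1]$ define
$$\chi(H)=2v(H)-|H|,\qquad\omega_K(H)=K^{|H|}\varepsilon^{\chi(H)},\qquad K\in[5,6].$$

### 4.1 The a priori bound

**Lemma 7.** Fix $\varepsilon$. If $c$ is bounded away from $0$, then $\|x\|_5\le3$ for large $n$. If $\varepsilon=1$, the same holds for all $c\le4$.

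*Proof.* The second claim follows from $|Y|\le1+X/q$ and domination.

For the first, let $S=V(H)$ and work under $\mathbb P^S$. Since $|Y_H|\le\exp(\tilde O(1))$, negligible events may be discarded. Condition on $\Gamma=G-S$ satisfying (4.1). Let $I$ have the hard-core law $\nu$ on $\Gamma$. Let $C_k$ be the set of vertices of $\Gamma$ with exactly $k$ neighbours in $I$. By domination, $|I|\le2c\sqrt n$ w.o.p.

We use the Stein–Chen characterisation in the following form, which is immediate from tightness.

> (P) Suppose distributions $\pi$ on $\{0,1,\dots\}$ have bounded means, $m$ is bounded, and $k\pi_k-m\pi_{k-1}\to0$ for each fixed $k\ge1$. Then $\pi_0=e^{-m}+o(1)$.

*Step 1: for each $U\subseteq V(\Gamma)$, w.o.p. $|C_0\cap U|=e^{-\mu}|U|+o(n)$ and $|I|=(b+o(1))\sqrt n$.*

We use Chatterjee's exchangeable-pair argument [C]. Consider the $\nu$-reversible chain that adds each available vertex at rate $\lambda$ and deletes each vertex of $I$ at rate $1$. Fix $k\ge1$, and let $\Phi$ count the vertices of $U$ with at least $k$ neighbours in $I$. The generator sends $\Phi$ to
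$$f=\lambda\,e(C_0\setminus I,\,C_{k-1}\cap U)-k|C_k\cap U|.$$
One move changes $f$ by $O(\sqrt n)$. The sum over all moves of the rate times $|\nabla\Phi|$ is $O(n)$. Reversibility therefore gives
$$\big|\mathbb E_\nu fe^{\theta f}\big|=\tfrac12\Big|\mathbb E_\nu\sum_{\text{moves}}\text{rate}\cdot\nabla\Phi\,\nabla e^{\theta f}\Big|=O(|\theta|n^{3/2})\,\mathbb E_\nu e^{\theta f}.$$
Hence $\mathbb E_\nu e^{\theta f}\le\exp(O(\theta^2n^{3/2}))$, and $|f|\le n^{0.9}$ w.o.p.

Put $m=\lambda q|C_0|$. By (4.1), $k|C_k\cap U|=m|C_{k-1}\cap U|+o(n)$. Also $\sum_kk|C_k|=O(n)$. So (P) gives $|C_0\cap U|=e^{-m}|U|+o(n)$. Taking $U=V(\Gamma)$ yields $me^m=cb+o(1)=\mu e^\mu+o(1)$. Thus $m=\mu+o(1)$.

For the size of $I$, use the identity
$$(j+1)\,\nu(|I|=j+1)=\lambda\,\mathbb E_\nu\big[|C_0\setminus I|;\,|I|=j\big].$$
Up to a negligible error, the right side is $(b+o(1))\sqrt n\,\nu(|I|=j)$. So these probabilities decay geometrically outside $(b\pm\eta)\sqrt n$, for any fixed $\eta>0$. This completes Step 1.

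*Step 2.* For $J\subseteq S$, let $N_J$ be the set of vertices of $\Gamma$ with a $G$-neighbour in $J$. *We claim that w.o.p., for all $J$ with $|J|\le3$,*
$$\nu(I\cap N_J=\emptyset)=e^{-\mu|J|}+o(1).\tag{4.2}$$

Deleting the edges inside $S$ shows that the joint law of $(N_{\{y\}})_{y\in S}$ is at most $(1+\lambda)^{|S|^2}\nu^{\otimes S}\le2\nu^{\otimes S}$. By Step 1, each of these sets has size $(b+o(1))\sqrt n$ w.o.p. By domination, their pairwise intersections have size $o(\sqrt n)$ w.o.p. So $|N_J|=(b|J|+o(1))\sqrt n$.

Let $\xi_y=\mathbf 1_{y\in C_0}-e^{-\mu}$ and $\kappa(y,y')=\mathbb E_\nu\xi_y\xi_{y'}$. Apply Step 1 to the set where $\kappa(y,\cdot)$ is positive and to its complement. This gives $\sum_{y'}|\kappa(y,y')|=o(n)$, uniformly in $y$. The set $N_J$ is dominated by a Bernoulli$(3p)$ set. By Chernoff's bound, w.o.p. $\sum_{y'\in N_J}|\kappa(y,y')|=o(\sqrt n)$ for every $y$.

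For such a set $N_J$ we have $\mathbb E_\nu(\sum_{y\in N_J}\xi_y)^2=o(n)$. Hence $\lambda|C_0\cap N_J|-\mu|J|\to0$ in $L^2(\nu)$. Finally, $\mathbb E_\nu|I\cap N_J|=O(1)$ and
$$k\,\nu(|I\cap N_J|=k)=\lambda\,\mathbb E_\nu\big[|(C_0\setminus I)\cap N_J|;\ |I\cap N_J|=k-1\big].$$
So (P) gives (4.2).

*Step 3.* Split according to the value $R$ of $G[S]\setminus H$. Let $S_1=V(R)$. Let $S_2$ be the set of other vertices of $S$ with at least two $H$-neighbours in $S_1$, and let $S_3$ be the rest. Then $|H|\ge2|S_2|+\frac12\sum_{z\in S_3}\deg_H z$, so
$$\chi(H)\le4|R|+\tfrac32\,\big|\{z\in S_3:\deg_Hz\le3\}\big|.$$
Hence $S_3$ contains an $H$-independent set $S_0$ of vertices of degree at most $3$, with $|S_0|\ge(\chi(H)-4|R|)/6$.

Condition also on all edges that do not meet $S_0$. The neighbourhoods of the vertices $z\in S_0$ are now mutually independent. The set $N_H(z)$ spans no edge of $H$, since $H$ is triangle-free. It spans no edge of $R$, since $z\in S_3$. So for $J\subseteq N_H(z)$, the probability that $N_G(z)\cap S=J$ is proportional to
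$$\lambda^{|J|}\nu(I\cap N_J=\emptyset)=(1+o(1))q^{|J|}.$$
Therefore $\prod_{y\in N_H(z)}Y_{zy}$ has conditional mean $o(1)$. For large $n$ this is at most $\varepsilon^6$ in absolute value.

Bound the remaining factors by $1+X/q$ and use domination. Up to a negligible error,
$$|x(H)|\le\sum_Rp^{|R|}\,5^{|H|}\varepsilon^{\chi(H)-4|R|}\le\omega_5(H)(1+p\varepsilon^{-4})^{|S|^2}\le2\omega_5(H).\qquad∎$$

### 4.2 The equations

For each nonempty $H\in\mathcal H$ fix an edge $uv$. Put $H'=H-uv$ and $S=V(H)$. Resampling the pair $uv$ gives the exact identity
$$\mathbb E^SY_H=\mathbb E^S\Big[Y_{H'}\Big(e^\mu\prod_{w\ne u,v}(1-X_{uw}X_{vw})-1\Big)\Big].\tag{4.3}$$
We expand the right side in the monomials $Y_F$ with $F$ triangle-free.

**Vertices $w\in S$.** Let $F$ be triangle-free. On triangle-free graphs $G$,
$$X_{xy}Y_F=\begin{cases}(1-q)(Y_F+Y_{F-xy}),&xy\in F,\\[2pt] q(1+Y_{xy})\,Y_{F_0}\prod_z(-1-Y_{xz}-Y_{yz}),&xy\notin F.\end{cases}\tag{4.4}$$
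Here $z$ runs over the common neighbours of $x$ and $y$ in $F$, and $F_0$ is $F$ without the edges $xz,yz$. The second line follows from $X_{xy}(1+Y_{xz})(1+Y_{yz})=0$. Every graph produced is a triangle-free subgraph of $F+xy$.

Deleting one or both of $xz,yz$ does not decrease $\chi$, apart from the possible loss of $x$ and $y$. Also $K^{-2}+2K^{-1}\le1$. So in either line of (4.4), the graphs produced have total weight at most $C\omega_K(F)$, where $C=C(\varepsilon)$.

Multiply $Y_{H'}$ by the factors $1-X_{uw}X_{vw}$ one at a time. When $w$ is processed, at least one of $uw,vw$ is absent from every current graph, because $H$ is triangle-free. That edge supplies a factor $q$. We obtain
$$Y_{H'}\prod_{w\in S\setminus\{u,v\}}(1-X_{uw}X_{vw})=\sum_F\gamma_F(q)Y_F,$$
where each $F$ is triangle-free and omits $uv$. The $\gamma_F$ are polynomials. After enlarging $C$,
$$\gamma_F(0)=\mathbf 1_{F=H'},\qquad\sum_F\big|[q^j]\gamma_F\big|\,\omega_K(F)\le C\,(Cv(H))^j\,\omega_K(H).\tag{4.5}$$

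**Vertices $w\notin S$.** Use
$$1-X_{uw}X_{vw}=(1-q^2)-q^2(Y_{uw}+Y_{vw}+Y_{uw}Y_{vw}).$$
For $\mathbf k=(k_1,k_2,k_3)$ put $r=k_1+k_2+k_3$ and $\mathbf k!=k_1!k_2!k_3!$. Form $F^{\mathbf k}$ from $F$ by adding $k_1$ new vertices joined to $u$, $k_2$ joined to $v$, and $k_3$ joined to both. This graph is triangle-free, and $\omega_K(F^{\mathbf k})\le K^{2r}\omega_K(F)$. By symmetry, (4.3) becomes
$$\mathbb E^SY_H=-\mathbb E^SY_{H'}+\sum_{F,\mathbf k}\frac{\gamma_F(b\delta)\beta_r(\delta)}{\mathbf k!}\,\mathbb E^SY_{F^{\mathbf k}},\tag{4.6}$$
where
$$\beta_r(\delta)=(-\mu)^re^\mu(1-\mu\delta^2)^{\delta^{-2}-v(H)-r}\prod_{l=0}^{r-1}\big(1-(v(H)+l)\delta^2\big).$$
On the disc $|\delta|\le1/(4(v(H)+r))$, the function $\beta_r$ is even, holomorphic and $O(|\mu|^r)$. Its value at $0$ is $(-\mu)^r$.

**The leading part.** At $\delta=0$, equation (4.6) reads
$$x(H)=\sum_{r\ge1}\frac{(-\mu)^r}{\mathbf k!}\,x(H'^{\,\mathbf k}).$$
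If $i$ of the vertices $u,v$ are isolated in $H'^{\,\mathbf k}$, then
$$\chi(H'^{\,\mathbf k})-\chi(H)=1+k_1+k_2-2i.$$
Here $i\le1$, and $i=0$ if $k_3\ge1$. So the difference is at least $1$, with one exception. The exception occurs when an end of $uv$ is a leaf of $H$ and $\mathbf k$ attaches a single new leaf to the other end. In that case $H'^{\,\mathbf k}\cong H$.

Let $\ell\in\{0,1,2\}$ be the number of leaves of $H$ among $u,v$. Move the term $-\ell\mu\,x(H)$ to the left of (4.6) and divide by $1+\ell\mu$. Define $T_j$ to be the coefficient of $\delta^j$ in the resulting right side. Then
$$\|T_0\|_K\le\varepsilon\,(e^{3\mu K^2}-1).$$
For small $c$ take $\varepsilon=1$. Otherwise take $\varepsilon$ to be a small enough absolute constant. In both cases $\|T_0\|_K\le1/2$.

The rest of hypothesis (a) of Lemma 6, with $\Lambda=1$, follows from (4.5), Cauchy's estimate for $\beta_r$, and the factor $1/\mathbf k!$. With $\varepsilon$ small, (a) also holds for complex $b$ near $[0,b(4.4)]$. Hypothesis (b) is Lemma 7.

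To check (c), let $|H|\le\log^2n$, so that $\omega_5(H)\ge e^{-O(\log^2n)}$. Every edge of $F^{\mathbf k}$ meets $S$, so domination gives $|\mathbb E^SY_{F^{\mathbf k}}|\le5^{|F|+2r}$. Also $|\beta_r(n^{-1/2})|\le e^\mu\mu^r$. Hence the terms with $r>\log^{10}n$ contribute $O(e^{-\log^{10}n})$, both to (4.6) and to each $T_jx$. In the remaining terms, replace the expectations by entries of $x$, at negligible cost. Truncating the Taylor series of their coefficients then gives (c).

Since $T_0\mathbf 1_\emptyset=0$, we have $x_0=\mathbf 1_\emptyset$. Lemma 6 yields
$$\mathbb E^*X_{12}=q\Big(1+\sum_{j=1}^3\delta^jx_j(K_2)+\tilde O(\delta^4)\Big),$$
where the $x_j(K_2)$ are analytic in $b$.

Let $Z^*$ be $Z$ or $Z(\mathcal D)$, as in the definition of $\mathbb P^*$. Then
$$c\frac d{dc}\log\big[(1-p)^{\binom n2}Z^*\big]=\binom n2\frac{\mathbb E^*X_{12}-p}{1-p}.$$
Accordingly, define $f_j$ by $f_j(0)=0$ and
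$$cf_j'(c)=[\delta^j]\ \frac{1-\delta^2}{2(1-c\delta)}\Big(b-c+b\sum_{i\ge1}\delta^ix_i(K_2)\Big).\tag{4.7}$$
These functions are analytic on $[0,4.4]$, because $b/c$ is. Integrate from $0$, noting that $Z(\mathcal D)\sim Z$ at $c=4$. This proves the following.

**Proposition 8.** If $\limsup c\le c^*$, then $(1-p)^{\binom n2}Z^*\sim\mathrm{Dis}$.

### 4.3 The first two coefficients

From (4.7), $cf_0'=(b-c)/2$. Since $c\,db/dc=b/(1+2\mu)$, this gives the stated $f_0$.

The vector $x_1$ is the unique vector of finite norm, vanishing at $\emptyset$, for which $\mathbf 1_\emptyset+\delta x_1$ solves (4.6) modulo $\delta^2$. Put $\varphi(F)=\sum_{H\subseteq F}x_1(H)$. The value assigned to $X_F/q^{|F|}$ is then $1+\delta\varphi(F)$ if $F$ is triangle-free, and $0$ otherwise.

Equation (4.3) is an alternating sum, over $F\subseteq H'$, of the same equation with $X_F/q^{|F|}$ in place of $Y_{H'}$. Let $s(F)$ count the pairs of vertices with a common neighbour in $F$. Write $\langle g\rangle=e^\mu\sum_kg(k)(-\mu)^k/k!$. The coefficient of $\delta$ in the equation for $F$ is
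$$\varphi(F+uv)=\big\langle\varphi(F^{(0,0,k)})\big\rangle-b\,\big(s(F+uv)-s(F)\big).\tag{4.8}$$
The last term arises because a neighbour $w$ of $u$ contributes $-q$ exactly when $F+vw$ is triangle-free, and likewise with $u,v$ exchanged.

Try $\varphi(F)=-b\,s(F)+\alpha_1\sum_y\binom{\deg_F y}2+\alpha_2|F|$. The corresponding $x_1$ is bounded and supported on $K_2$ and the graphs $K_{2,k}$. Since $\chi(K_{2,k})=4$, it has finite norm.

Let $d=\deg_Fu+\deg_Fv$. Passing from $F$ to $F^{(0,0,k)}$ increases the three statistics by
$$\mathbf 1_{k\ge1}+kd+\tbinom k2,\qquad k+kd+2\tbinom k2,\qquad 2k,$$
respectively. So (4.8) becomes
$$\alpha_1d+\alpha_2=-b\big(1-e^\mu-\mu d+\tfrac12\mu^2\big)+\alpha_1(\mu^2-\mu-\mu d)-2\mu\alpha_2.$$
This holds for every $d$ when
$$\alpha_1=\frac{b\mu}{1+\mu},\qquad(1+2\mu)\alpha_2=c-b+\frac{b\mu^2}2-\frac{2b\mu^2}{1+\mu}.$$
Thus $x_1(K_2)=\alpha_2$ and $cf_1'=\frac12(b\alpha_2+c(b-c))$. Differentiation confirms that $f_1=\psi(b)-(c-b)^2/4$.

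## 5. The ordered phase

In this section $4.3\le c\le2\sqrt{\log n}$, so $9.2\le M\le3\log n$. Put $t=e^{-0.9M}$.

Call an ordered partition $(A,B)$ *balanced* if $\tau=(|A|-|B|)/n$ satisfies $|\tau|\le1/10$. The *defect graph* of $G$ is $D=G[A]\cup G[B]$. Let $\Omega_{A,B}$ be the family of triangle-free graphs with $\Delta(D)\le0.06/\lambda$. Let $\Omega$ be the union of these families over balanced partitions. Then $\Omega\cap\mathcal D=\emptyset$.

Given $D$, the edges between $A$ and $B$ follow the hard-core model on the Cartesian product $\Gamma_D=D[A]\,\square\,D[B]$, as observed in [JPP]. This graph has vertex set $A\times B$ and maximum degree at most $2\Delta(D)$. Let $\Xi(D)$ be its hard-core partition function. We use repeatedly that a hard-core set misses a given set $U$ with probability at least $(1+\lambda)^{-|U|}$.

### 5.1 Reduction to a fixed partition

**Lemma 9.** If $\liminf c\ge c^*$, then $\mathbb P(\mathcal D\cup\Omega)\to1$. If $\liminf c>c^*$, then $\mathbb P(\Omega)\to1$.

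*Proof.* If $c\to\infty$, use (Q4). Otherwise we may assume that $c$ converges. By Proposition 5, it suffices to prove the first claim.

Define $\operatorname{dist}$ using the non-constant minimiser. Given $G$, choose a bisection with probability proportional to $\exp(-n^{-1/4}\operatorname{dist}(G;A,B))$. This is the exponential mechanism of [MT]. The chosen distance is within $n^{4/3}$ of the minimum w.o.p. So, outside probability $o(1)$, either $G\in\mathcal D$ or the chosen distance is $o(n^{3/2})$. We may also assume $\Delta(G)\le2c\sqrt n$.

Fix a vertex $v$. Condition on $(A,B)$ and $\Gamma=G-v$, with $\operatorname{dist}(\Gamma;A,B)=o(n^{3/2})$. Adding $O(\sqrt n)$ edges changes the probability of a bisection by a factor $e^{o(\sqrt n)}$. So on sets of size at most $2c\sqrt n$, the conditional law of $N(v)$ is at most $e^{o(\sqrt n)}$ times the hard-core law on $\Gamma$.

By Harris's inequality and (1.1), the hard-core partition function of $\Gamma$ is at least
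$$(1+\lambda)^{|A|-1}(1-p^2)^{|\Gamma[A]|}=e^{(M-w_0M^2/2+o(1))/p}\ge e^{(M-0.01)/p}.$$
By Lemma 4, the independent sets with $x/p$ vertices in $A$ and $y/p$ in $B$ have total weight at most $e^{(\phi+o(1))/p}$, where
$$\phi=x\log\frac{eM}x+y\log\frac{eM}y-0.99xy.$$

We claim that $\phi\le M-0.05$ whenever $x,y\ge0.05$. If $x,y\ge1$, then $xy\ge x+y-1$ gives $\phi\le2Me^{-0.99}+0.99\le M-1$. If $0.05\le x\le1$, maximising over $y$ gives
$$\phi-M\le x\log\frac{eM}x-M(1-e^{-0.99x})\le x\Big[\log\frac{eM}x-M\Big(0.99-\frac x2\Big)\Big].$$
The bracket is convex in $x$ and decreasing in $M\ge9$. At $M=9$ it is below $-1$ at both endpoints. The claim follows by symmetry. Hence, outside probability $e^{-\Omega(\sqrt n)}$, the vertex $v$ has at most $0.05/p$ neighbours on one of the two sides.

Let $U_v$ be the set of vertices with more than $0.04/p$ neighbours on their own side in $\Gamma$. Since $w_0M<0.002$, we have $|U_v|=o(n)$. By domination, $v$ has at most $0.005/p$ neighbours in $U_v$, again outside probability $e^{-\Omega(\sqrt n)}$.

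Take a union bound over $v$. Now move to the opposite side every vertex that has more than $0.05/p$ neighbours on its own side in $G$. The moved set lies in $U_v\cup\{v\}$ for every $v$. So the new partition is balanced, and all its defect degrees are at most $0.055/p<0.06/\lambda$. ∎

**Lemma 10.** $Z(\Omega)\sim\frac12\sum_{(A,B)\text{ balanced}}Z(\Omega_{A,B})$.

*Proof.* It suffices to show that a graph drawn from $\mathbb P(\cdot\mid\Omega_{A,B})$ lies w.o.p. in no $\Omega_{A',B'}$ with $\{A',B'\}\ne\{A,B\}$.

Such a partition is obtained by moving $k$ vertices, where $1\le k\le n/2$. Let $Q$ be the set of pairs in $A\times B$ that become internal. Then $|Q|\ge0.45nk-k^2/2\ge nk/5$. At most $0.06k/\lambda$ of these pairs can be edges.

Condition on $D$, and multiply the activities on $Q$ by $s\in[0,1]$. The $s$-derivative of the log partition function is at least $\lambda|Q|(1+\lambda)^{-2\Delta(D)-1}\ge0.8\lambda|Q|$. So $\mathbb E\,2^{-|G\cap Q|}\le e^{-0.4\lambda|Q|}\le e^{-1.4k/\lambda}$. By Markov's inequality, the event has probability at most $e^{-k/\lambda}$. Finally, $\sum_{k\ge1}n^ke^{-k/\lambda}$ is negligible. ∎

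### 5.2 The defect equations

Fix a balanced $(A,B)$. Put $M_A=\lambda^2|A|=M(1+\tau)$ and $M_B=\lambda^2|B|=M(1-\tau)$. For $0<z\le1$, give each admissible defect graph $D$ weight $(z\lambda)^{|D|}\Xi(D)$. In this subsection $X$ denotes the edge indicators of $D$, and $\mathbb E_z$ is the corresponding expectation. We have
$$\log Z(\Omega_{A,B})=|A||B|\log(1+\lambda)+\int_0^1\mathbb E_z|D|\,\frac{dz}z.\tag{5.1}$$

Let $\mathcal H$ consist of the triangle-free graphs whose components are coloured $A$ or $B$. Set $x(H)=\lambda^{-|H|}\mathbb E_zX_H$ if $|H|\le\log^{11}n$, and $x(H)=0$ otherwise. We apply Lemma 6 with
$$\delta=\lambda,\qquad\Lambda=M,\qquad\omega_K(H)=(Kt)^{|H|},\qquad K\in[2,3].$$

**The a priori bound.** For $u,v\in A$, let $R_{uv}=\Xi(D+uv)/\Xi(D-uv)$. Pairs in $B$ are treated symmetrically throughout. Adding $uv$ to $D$ adds to $\Gamma_D$ the $|B|$ disjoint edges $\{uw,vw\}$, $w\in B$. Add them one at a time. Each multiplies the partition function by one minus the probability that both its ends are occupied. Therefore
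$$R_{uv}\le\exp\big(-M_Be^{-\lambda(4\Delta(D)+2)}\big).\tag{5.2}$$
In particular $R_{uv}\le e^{-0.7M}$. So $D$ is dominated by independent edges of probability $\lambda e^{-0.7M}$. By Chernoff's bound, w.o.p.
$$\lambda\Delta(D)\le1.1Me^{-0.7M}+n^{-1/10}<0.02.$$
On this event, (5.2) improves to $R_{uv}\le t\exp(3.96M^2e^{-0.7M}+o(1))\le1.8t$. Also on this event, adding an edge cannot violate the degree restriction. Hence, for $uv\in H$ and up to a negligible error,
$$\mathbb E_zX_H=z\lambda\,\mathbb E_z\Big[X_{H-uv}(1-X_{uv})\prod_{w\in A\setminus\{u,v\}}(1-X_{uw}X_{vw})\;R_{uv}\Big].\tag{5.3}$$
Induction on $|H|$ gives $\|x\|_2\le1$, which is hypothesis (b).

**Expanding $R_{uv}$.** For $y,y'\in A\times B$, let $\iota(y,y')$ indicate that $y$ and $y'$ are equal or adjacent in $\Gamma_{D+uv}$. Thus $\iota$ is $0$, $1$, or a single edge indicator of $D$. The cluster expansion [SS] is
$$\log\Xi(D+uv)=\sum_{k\ge1}\frac{\lambda^k}{k!}\sum_{y_1,\dots,y_k}\ \sum_{g\text{ connected on }[k]}\ \prod_{ij\in g}\big(-\iota(y_i,y_j)\big).$$
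It converges because $\lambda(\Delta(\Gamma_{D+uv})+1)\le0.13<1/e$.

Call $ij$ *special* if $\{y_i,y_j\}=\{uw,vw\}$ for some $w$. Then $\log R_{uv}$ is the same sum, restricted to graphs $g$ that contain a special pair.

Order the pairs $ij$ with the special ones first, and otherwise lexicographically. Group the graphs $g$ by their minimum spanning tree $\mathcal T$, in the manner of Penrose (see [SS]). The tree contains a special pair exactly when $g$ does. Each group sums to
$$\prod_{ij\in\mathcal T}(-\iota)\prod_{ij\in\mathcal T^+}(1-\iota),$$
where $\mathcal T^+$ is a set of non-edges determined by $\mathcal T$ and the order. Mark the first special edge of $\mathcal T$, and orient it from $uw$ to $vw$. The terms with $k=2$ sum to $-M_B$.

In (5.3), take out the factor $e^{-M_B}$. Expand the exponential of the remaining terms, and expand the product over $w$. A *shape* consists of

* the number $r$ of factors $-X_{uw}X_{vw}$ chosen, and
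* a list of $l\ge0$ labelled trees, of orders $k_1,\dots,k_l\ge3$, each with a marked oriented edge.

Its *size* is $s=r+\sum(k_i-2)$. It carries the factor $1/(r!\,l!\prod k_i!)$.

Finally expand the factors $1-\iota$ and $1-X_{uv}$. Every term is now a multiple of some $X_F$ with $F\supseteq H-uv$. Discard those in which $F$ contains a triangle, since they vanish. Group the rest by the pattern of coincidences among their vertices. Choosing a previously unseen vertex of $A$ gives the factor $M_A\lambda^{-2}$ minus the number of vertices of $A$ already seen, and similarly for $B$. Thus a shape contributes to $x(H)$ an expression
$$ze^{-M_B}\sum_FQ_F(\lambda)\,x(F).\tag{5.4}$$
Each $Q_F$ is a Laurent polynomial in $\lambda$ whose coefficients are polynomials in $M_A,M_B$.

**Bounding the coefficients.** Allow $M_A,M_B$ to be complex, with
$$|M_A-M|\le M/10,\qquad|M_B-M|\le M/10.\tag{5.5}$$
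Put $m=|H|$ and $\sigma=0.15/M$. Note that $2.2KMt\le\sigma$. A term involves at most $V=2m+2s$ vertices.

We majorise $\sum_FQ_F(\lambda)(Kt)^{|F|-m+1}$, taking the absolute value of each coefficient of each $Q_F$. Make the choices in the order listed below. Each new defect edge costs $Kt\lambda$. A free choice of a vertex on a given side costs $1.1M\lambda^{-2}+2V$.

1. A factor $X_{uw}X_{vw}$ has at least one new edge, since $H$ is triangle-free. It costs $(1.1M+2V\lambda^2)(Kt)^2+mKt\lambda$.
2. The marked edge of a tree costs $1.1M+2V\lambda^2$.
3. Each further point of that tree, taken outwards from the marked edge, carries a factor $\lambda$. It needs no new edge in at most $m+2s$ cases. So it costs $(m+2s)\lambda+2Kt(1.1M+2V\lambda^2)$.
4. There are at most $s^2+1$ factors $1-\iota$ and $1-X_{uv}$. Each costs $1+Kt\lambda$, because a factor $1-X_{xy}$ vanishes if $xy$ is already present.

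Each of the $s$ steps of type 1 or 3 is majorised by $\sigma+(m+2s)\lambda+V\lambda^2$. In particular, no negative powers of $\lambda$ occur. The whole shape is majorised by
$$W\,(1+V\lambda^2)^l\Big(1+\frac{(m+2s)\lambda+V\lambda^2}\sigma\Big)^s(1+Kt\lambda)^{s^2+1},\qquad W=\frac{\sigma^s(1.1M)^l}{r!\,l!\prod k_i!}.\tag{5.6}$$
There are $2(k-1)k^{k-2}\le2e^{k-3}k!$ marked trees of order $k\ge3$. Hence
$$\Psi(y):=\sum_{\text{shapes}}Wy^s\le\exp\Big(\sigma y+\frac{0.33y}{1-e\sigma y}\Big),\qquad\Psi(1)\le1.5,\quad\Psi(3)\le3.3.\tag{5.7}$$

Define $T_j$ by taking the coefficient of $\lambda^j$ in (5.4), summing over shapes, and averaging over the edges $uv\in H$. The averaging makes the definition symmetric in $A$ and $B$. Since $|e^{-M_B}|\le t$, we get $\|T_0\|_K\le1.5z/K\le3/4$. The rest of hypothesis (a) follows from (5.6) and (5.7).

For (c) we must also bound the tail of the actual expansion of (5.3). Fix $D$, and leave the factors $1-\iota\in[0,1]$ unexpanded. Each further point of a tree has at most $0.13/\lambda$ positions, and $0.26e<1$. So the sum of the absolute values of all terms, weighted by $2^s$, is at most $3^{\operatorname{codeg}_D(u,v)}e^{O(M)}$. By the domination of $D$, this has mean $n^{O(1)}$.

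Thus shapes with $s>\log^5n$ contribute at most $n^{O(1)}2^{-\log^5n}$ to (5.3). This is small enough, since $(\lambda t)^m\ge e^{-O(\log^3n)}$ when $m\le\log^2n$. By (5.7), these shapes may also be omitted from $T_jx$. The other shapes have $|F|\le\log^{11}n$. By (5.6), their terms of degree at least $L$ in $\lambda$ total $\tilde O(\lambda^L)\omega_2(H)$. This proves (c).

### 5.3 The partition function

Let $e_A$ and $e_B$ be the single edges of the two colours. Then
$$\mathbb E_z|D|=\tfrac12\lambda^{-3}\sum_{C\in\{A,B\}}M_C(M_C-\lambda^2)\,x(e_C).$$
With $x_i$ as in (3.1), define
$$G_j(M_A,M_B)=\int_0^1[\lambda^j]\Big(\tfrac12\sum_CM_C(M_C-\lambda^2)\sum_i\lambda^ix_i(e_C)\Big)\frac{dz}z.$$
Every $T_j$ has a factor $z$, so $x_i(e_C)=O(z)$ and the integral converges. In (5.1), the range $z<n^{-10}$ contributes $o(1)$, since $\mathbb E_z|D|\le zn^2$. Lemma 6 therefore gives, uniformly over balanced partitions,
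$$\log Z(\Omega_{A,B})=|A||B|\log(1+\lambda)+\sum_{j=0}^3\lambda^{j-3}G_j(M_A,M_B)+o(1).\tag{5.8}$$
The $G_j$ are symmetric, and holomorphic in each polydisc (5.5) with $M\ge9.2$. We have $\|x_0\|_2=1$, and so $|x_0(e_C)|\le1.5zt$. On (5.5) this gives
$$|G_0|\le2M^2t\le0.043,\qquad G_j=O(M^{O(1)}t).\tag{5.9}$$

We now sum over partitions. The function $\tau\mapsto G_0(M(1+\tau),M(1-\tau))-G_0(M,M)$ is even. By the Schwarz lemma, its absolute value is at most $400tM^2\tau^2\le0.11M^2\tau^2$. Write it as $\kappa(M)M^2\tau^2+O(M^2\tau^4)$, where $|\kappa|\le400t$.

Put $y=M\lambda^{-3/2}\tau$. As $|A|$ varies, $y$ runs over a lattice of spacing $\sqrt\lambda$. We have
$$(1+\lambda)^{|A||B|}=(1+\lambda)^{n^2/4}e^{-(1+o(1))y^2}.$$
The terms with $j\ge1$ in (5.8) differ from their values at $\tau=0$ by $o(y^2)$. The coefficient $\binom n{|A|}$ is at most the central binomial coefficient, and is asymptotic to it for bounded $y$. Gaussian summation and Lemma 10 now give
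$$B_n(p)\sim2^n(2np)^{-1/2}(1-p)^{n^2/4-n/2},\tag{5.10}$$
$$(1-p)^{\binom n2}Z(\Omega)\sim B_n(p)\exp\Big(\sum_{j=0}^3\lambda^{j-3}G_j(M,M)-\tfrac12\log(1-\kappa(M))\Big).$$

Substitute $\lambda=p/(1-p)$, $M=c^2/(2(1-p)^2)$ and $p=cn^{-1/2}$. Define $g_j(c)$ to be the coefficient of $n^{(3-j)/2}$ in the Taylor expansion of the exponent. By (5.9) and Cauchy's estimate, the remainder after $j=3$ is $o(1)$, and $g_j(c)=O(e^{-0.4c^2})$. We have proved the following.

**Proposition 11.** For $4.3\le c\le2\sqrt{\log n}$, we have $(1-p)^{\binom n2}Z(\Omega)\sim\mathrm{Ord}$.

To compare the phases we need two numerical bounds.

**Lemma 12.** We have $|g_0'|\le0.003$ on $[4.3,4.4]$, and $|g_1(c^*)|\le0.2$.

*Proof.* Let $M=c^2/2$, and restrict the $G_j$ to the diagonal. Then
$$g_0=\frac{G_0}{c^3},\qquad g_1=G_0'+\frac{G_1-3G_0}{2M}.$$
By (5.9) and Cauchy's estimate, $|G_0'|\le0.047$. The first claim follows.

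At $c^*$ we have $9.4<M<9.5$, so $1/\sigma<63.4$. For $s\ge1$ we have $s\le3^s/3$ and $s^2\le\frac49 3^s$. So (5.7) gives $\sum Ws\le0.77$ and $\sum Ws^2\le1.03$. The coefficient of $\lambda$ in (5.6), summed over shapes, is therefore at most $49m+131$. Since $\|x_0\|_2=1$ and $M_A=M_B=M$,
$$|(T_1x_0)(H)|\le ze^{-M}(2t)^{m-1}(49m+131)\le180\,ze^{-M}(3t)^{m-1}.$$
As $\|T_0\|_3\le1/2$, it follows that $|x_1(e_C)|\le360ze^{-M}$. Thus $|G_1|/(2M)\le180Me^{-M}<0.141$, and $|g_1|\le0.047+0.141+0.007<0.2$. ∎

## 6. Proofs of the theorems

### Proof of Theorem 1

Suppose first that $c\ge2\sqrt{\log n}$. Then $\mathrm{Ord}\sim B_n(p)$. The sum defining $B_n(p)$ is dominated by balanced partitions. For these, the random bipartite graph is connected with probability $1-o(1)$, and so has a unique bipartition. Hence $B_n(p)\sim\Pr(G(n,p)\text{ is bipartite})$, and (Q5) completes this case.

For smaller $c$, Propositions 5, 8 and 11 and Lemma 9 give
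$$P_n(p)\sim\begin{cases}\mathrm{Dis}&\text{if }\lim c<c^*,\\ \mathrm{Dis}+\mathrm{Ord}&\text{if }\lim c=c^*,\\ \mathrm{Ord}&\text{if }\lim c>c^*.\end{cases}$$
On $[4.3,4.4]$, formula (5.10) shows that $\log(\mathrm{Ord}/\mathrm{Dis})=E_n(c)+o(1)$, where
$$E_n(c)=n^{3/2}D_0(c)+nD_1(c)+n^{1/2}D_2(c)-\tfrac14\log n+D_3(c).$$
The $D_j$ are analytic, with
$$D_0=-\frac c4+g_0-f_0,\qquad D_1=\log2-\frac{c^2}8+g_1-f_1.$$
The limit in (Q1) is continuous in $c$, so $D_0(c^*)=0$. By Lemma 12, $D_0'=\frac14-\frac b{2c}+g_0'>0.1$ on $[4.3,4.4]$. So when $c$ converges to a point of this interval other than $c^*$, the extra term in Theorem 1 is exponentially smaller than the main one. The uniform statement follows by passing to subsequences. ∎

### Proof of Theorem 2

Let $c\to c^*$. By Proposition 5, outside probability $o(1)$ the graph is ordered exactly when it is not in $\mathcal D$. So it is ordered with probability $1/(1+e^{-E_n(c)})+o(1)$.

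At $c^*$ we have $b=1.1518\ldots$, $f_1=-2.644\ldots$ and $\log2-c^2/8=-1.662\ldots$. Lemma 12 gives $D_1(c^*)>0.78$. Therefore $E_n(c^*)\to+\infty$, which is the last assertion of the theorem.

Put $\vartheta=D_0'(c^*)<0.121$ and $a=D_1(c^*)/\vartheta>6$. The function $E_n$ has a zero at $c^*-(a+o(1))n^{-1/2}$. Let $p_c(n)$ be this zero divided by $\sqrt n$. At $p=p_c(n)+y/n^2$ we have $E_n\to\vartheta y$. ∎

### Proof of Theorem 3

Let $c$ converge in $(0,c^*)$ or in $(c^*,\infty)$. Let $\Phi(s)$ be the logarithm of $(1-p)^{-\binom n2}\mathrm{Dis}$ or of $(1-p)^{-\binom n2}\mathrm{Ord}$, respectively, as a function of $s=\log\lambda$. In the second case, replace $B_n(p)$ by the right side of (5.10). Then $\log Z=\Phi(s)+o(1)$, locally uniformly in $c$. Also $\Phi^{(k)}(s)=(\phi_k(c)+o(1))n^{3/2}$ for analytic functions $\phi_k$.

Evaluating $Z$ at $s+yn^{-3/4}$ shows that the moment generating function of $(|G|-\Phi'(s))/n^{3/4}$ converges to that of a centred normal variable with variance $\phi_2$.

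We upgrade this to a local limit theorem. Fix any bisection, and colour each crossing edge of $G$ red independently with a small constant probability $\gamma$. Given the non-red edges, the red edges follow a hard-core model with activity $\zeta=\gamma\lambda$. Its vertices are the crossing pairs that can be added without creating a triangle. Its maximum degree $\Delta'$ is at most $2\Delta(G)$.

Outside probability $O(n^{-3/2})$, we have $\Delta'\le4c\sqrt n$ and the model has $n'=\Omega(n^2)$ vertices. Indeed, by domination it suffices to count non-adjacent crossing pairs with no common neighbour in $G(n,p)$. This count has mean $\Theta(n^2)$, and its variance is $O(n^{5/2})$ by the Efron–Stein inequality.

The cluster expansion $\sum a_k\zeta^k$ of this model has $a_1=n'$ and $|a_k|\le n'k^{k-2}(\Delta'+1)^{k-1}/k!$. Since $1-\cos k\theta\le k^2(1-\cos\theta)$, for small $\gamma$ we get
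$$\sum_ka_k\zeta^k(\cos k\theta-1)\le-\tfrac12n'\zeta(1-\cos\theta).$$
Hence $|\mathbb Ee^{i\theta|G|}|\le\exp(-\Omega(n^{3/2}\theta^2))+O(n^{-3/2})$ for $|\theta|\le\pi$. In particular $\phi_2>0$. Fourier inversion gives $\mathbb P(|G|=m)\sim(2\pi\Phi''(s))^{-1/2}$ whenever $\Phi'(s)=m$.

By Proposition 5, $\phi_1(c)=c(w_0+w_1)/4$, where $(w_0,w_1)$ is the minimiser. This function maps $(0,c^*)$ increasingly onto $(0,m_-)$, and $(c^*,\infty)$ increasingly onto $(m_+,\infty)$. So for $m$ as in the theorem, we can solve $\Phi'(s)=m$ on the appropriate branch. The number of triangle-free graphs with $m$ edges equals $Z\lambda^{-m}\mathbb P(|G|=m)$, and is therefore asymptotic to
$$\frac{\exp(\Phi(s)-ms)}{\sqrt{2\pi\Phi''(s)}},\qquad\text{where }\Phi'(s)=m.\tag{6.1}$$

On the lower branch write $m/\binom n2=b/\sqrt n$. By the implicit function theorem, the solution $c$ is analytic in $(b,n^{-1/2})$ and equals $be^{b^2}$ at $n^{-1/2}=0$. By Stirling's formula, the logarithm of (6.1) divided by $\binom{\binom n2}m$ is
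$$\log\mathrm{Dis}+\binom n2\mathrm{KL}\Big(\frac b{\sqrt n}\,\Big\|\,p\Big)+\frac12\log\frac m{\Phi''(s)}+o(1),$$
where $\mathrm{KL}$ is the relative entropy between Bernoulli laws. Expand in powers of $n^{-1/2}$. The leading term is stationary in $c$, so the first two coefficients can be evaluated at $c=be^{b^2}$. They are
$$f_0+\frac c2\,h(b/c)=-\frac{b^3}6\qquad\text{and}\qquad f_1+\frac{(c-b)^2}4=\psi(b).\qquad∎$$

## References

* [BG] G. Borot, A. Guionnet, Asymptotic expansion of β matrix models in the one-cut regime, *Comm. Math. Phys.* 317 (2013).
* [C] S. Chatterjee, Stein's method for concentration inequalities, *Probab. Theory Related Fields* 138 (2007).
* [EKR] P. Erdős, D. Kleitman, B. Rothschild, Asymptotic enumeration of $K_n$-free graphs, *Atti dei Convegni Lincei* 17 (1976).
* [HL] D. Huang, S. Li, The lower tail of triangle counts in sparse random graphs, arXiv:2610.32879.
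* [JŁR] S. Janson, T. Łuczak, A. Ruciński, An exponential bound for the probability of nonexistence of a specified subgraph in a random graph, in *Random Graphs '87*, Wiley, 1990.
* [JPP] M. Jenssen, W. Perkins, A. Potukuchi, On the evolution of structure in triangle-free graphs, arXiv:2312.09202.
* [JPPS1] M. Jenssen, W. Perkins, A. Potukuchi, M. Simkin, Lower tails for triangles inside the critical window, arXiv:2411.18563.
* [JPPS2] M. Jenssen, W. Perkins, A. Potukuchi, M. Simkin, Sampling and counting triangle-free graphs near the critical density, arXiv:2410.22951.
* [JPPS3] M. Jenssen, W. Perkins, A. Potukuchi, M. Simkin, The replica symmetric solution for hypergraph independent sets in the critical regime, arXiv:2610.10433.
* [K] Y. Kohayakawa, Szemerédi's regularity lemma for sparse graphs, in *Foundations of Computational Mathematics*, Springer, 1997.
* [KP] M. Kwan, H. T. Pham, Nonlinear lower-tail large deviations at criticality, arXiv:2610.10233.
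* [KW] D. Kleitman, K. Winston, On the number of graphs without 4-cycles, *Discrete Math.* 41 (1982).
* [Ł] T. Łuczak, On triangle-free random graphs, *Random Structures Algorithms* 16 (2000).
* [MNPS] F. Mousset, A. Noever, K. Panagiotou, W. Samotij, On the probability of nonexistence in binomial subsets, *Ann. Probab.* 48 (2020).
* [MT] F. McSherry, K. Talwar, Mechanism design via differential privacy, *FOCS* 2007.
* [OPT] D. Osthus, H. J. Prömel, A. Taraz, For which densities are random triangle-free graphs almost surely bipartite?, *Combinatorica* 23 (2003).
* [PS] H. J. Prömel, A. Steger, On the asymptotic structure of sparse triangle free graphs, *J. Graph Theory* 21 (1996).
* [SS] A. Scott, A. Sokal, The repulsive lattice gas, the independent-set polynomial, and the Lovász local lemma, *J. Stat. Phys.* 118 (2005).
* [SW] D. Stark, N. Wormald, The probability of non-existence of a subgraph in a moderately sparse random graph, *Combin. Probab. Comput.* 27 (2018).
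* [W] N. Wormald, The perturbation method and triangle-free random graphs, *Random Structures Algorithms* 9 (1996).
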